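# The topological string/spectral theory correspondence for local $\mathbb P^2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Grassi–Hatsuda–Mariño conjecture for local $\mathbb P^2$ for every $\hbar>0$. It expresses the Fredholm determinant of the quantized mirror curve through curve counts. We also obtain the Wang–Zhang–Huang exact quantization condition for all sufficiently large eigenvalues. The starting point is Guo and Wu's form of the local/relative correspondence, which we read as a free-fermion expansion.

## 1. Introduction

Let $x_1,x_2$ be Heisenberg operators on $L^2(\mathbb R)$ with $[x_1,x_2]=i\hbar$. Put $x_3=-x_1-x_2$ and $U_j=e^{x_j}$. The quantized mirror curve of local $\mathbb P^2$ is the form sum
$$O=U_1+U_2+U_3 .$$
Its inverse is of trace class [KM, LST]. Let $\lambda_0\le\lambda_1\le\cdots$ be the eigenvalues of $O$, and set
$$\Xi(\kappa)=\det(1+\kappa O^{-1}),\qquad \kappa=e^\mu .$$

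Write $q^s=e^{i\hbar s}$, $\beta=2\pi/\hbar$ and $\tilde\hbar=4\pi^2/\hbar$. Let $M_d$ be the moduli space of stable one-dimensional sheaves on $\mathbb P^2$ of degree $d$ and Euler characteristic 1. Let $n_{g,d}$ be the Gopakumar–Vafa invariants of local $\mathbb P^2$, defined by Gromov–Witten theory. Put
$$\Omega_d(\hbar)=(-1)^{d-1}\sum_j\dim H^{2j}(M_d)\,q^{\,j-(d^2+1)/2},\qquad \mathcal G_d(\hbar)=\sum_g n_{g,d}\,(2\sin\tfrac\hbar2)^{2g}.$$
The Nekrasov–Shatashvili (NS) and Gopakumar–Vafa free energies are
$$F(t,\hbar)=\sum_{d,k\ge1}\frac{\Omega_d(k\hbar)\,e^{-dkt}}{2k^2\sin(k\hbar/2)},\qquad G(t,\hbar)=\sum_{d,k\ge1}\frac{\mathcal G_d(k\hbar)\,e^{-dkt}}{4k\sin^2(k\hbar/2)}.$$
Subscripts on $F$ denote derivatives. With CT the constant term in the quantum torus, the quantum mirror map is
$$t(\mu)=3\mu+3\sum_{n\ge1}\frac{(-1)^{n-1}}n\,\mathrm{CT}(O^n)\,\kappa^{-n}\qquad(|\kappa|>3).$$
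Define
$$
\begin{aligned}
J_0(t)&=\frac{t^3}{36\pi\hbar}+\Big(\frac\pi{6\hbar}-\frac\hbar{48\pi}\Big)t+A(\hbar),\\
J(t)&=J_0(t)+\frac1{2\pi}\,(tF_t+\hbar F_\hbar-F)+G(\beta t+\pi i,\tilde\hbar),\\
\Phi(t)&=\frac{t^2}{2\hbar}-\frac{\hbar+\tilde\hbar}8+3F_t(t+\pi i,\hbar)+3F_t(\beta t+\pi i,\tilde\hbar).
\end{aligned}
$$
Here $A(\hbar)=\frac34A_c(\hbar/\pi)-\frac14A_c(3\hbar/\pi)$, where
$$A_c(k)=\frac{2\zeta(3)}{\pi^2k}\Big(1-\frac{k^3}{16}\Big)+\frac{k^2}{\pi^2}\int_0^\infty\frac{x\log(1-e^{-2x})}{e^{kx}-1}\,dx .$$

Call $\hbar$ *generic* if $\hbar/2\pi$ is irrational and not a Liouville number. Almost every $\hbar$ is generic, and then so is $\tilde\hbar$. Lemma 2 shows that $J$ and $\Phi$ converge for generic $\hbar$ and large $\operatorname{Re}t$, and that they extend continuously to all $\hbar>0$.

**Theorem 1.** *Let $\hbar>0$.*

*(a) For all sufficiently large $|\kappa|$,*
$$\Xi(\kappa)=\Xi^{\rm top}(\kappa):=\sum_{n\in\mathbb Z}e^{J(t(\mu+2\pi in))}.$$
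*In particular, $\Xi^{\rm top}$ extends to an entire function whose zeros are exactly the $-\lambda_n$.*

*(b) For large $\lambda>0$ define the real number $\tau(\lambda)$ by $t(\log\lambda+\pi i)=3\tau+3\pi i$. For all sufficiently large $n$,*
$$\Phi\big(3\tau(\lambda_n)\big)=2\pi\big(n+\tfrac12\big).$$

Part (a) is the conjecture of Grassi, Hatsuda and Mariño [GHM] for local $\mathbb P^2$ (see the review [M]), with the NS free energy defined by sheaves. Part (b) is the condition conjectured in [WZH].

**Previous results.**

- Kashaev and Mariño [KM] found the kernel of $O^{-1}$. Laptev, Schimmer and Takhtajan [LST] proved the leading Weyl law.
- Doran, Kerr and Sinha Babu [DKS] proved consequences of the conjecture at $\hbar=2\pi$.
- Eigenfunctions were studied for rational $\hbar/2\pi$ in [Z] and for complex $\hbar$ in [KS].
- Four-dimensional limits of other geometries are treated in [BGT, BGR].
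- Fu, Guo and Zhang [FGZ] derived the NS vanishing blowup equation of [SWH, GG] from the local/relative correspondence. This is an identity of formal series and does not involve the operator. It corresponds to the vanishing of one factor in Proposition 3.

To my knowledge, (a) was not known for any value of $\hbar$. We do not treat other toric threefolds.

**Method.** Guo and Wu [GW] combine the all-genus local/relative correspondence [BFGW] with a sum over partitions for a local elliptic curve, in order to study Betti numbers. In §2 we use their formula to prove that $\Xi^{\rm top}$ converges and to factor it. In §§3–4 we show that the large zeros of $\Xi$ are zeros of this product. In §5 we match the asymptotics of the two functions for small $\hbar$. In §6 we pass to all $\hbar$.

The cancellation of poles in $J$ was discovered in the physics literature [HMMO]. The use of $\hbar$ together with $\tilde\hbar$ goes back to Faddeev's modular double. The link between the quantum mirror map and scattering diagrams is due to [GRZZ].

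Throughout, $C,c,\delta$ in estimates denote positive constants that may change from line to line.

## 2. The enumerative side

Put $\mathcal G_d^\circ=3d\,\Omega_d\sin(\hbar/2)/\sin(3d\hbar/2)$. Define $G^\circ$ and $J^\circ$ by replacing $\mathcal G_d$ with $\mathcal G^\circ_d$. Then $G^\circ(t+\frac{3i\hbar}2,\hbar)-G^\circ(t-\frac{3i\hbar}2,\hbar)=3iF_t(t,\hbar)$, and hence
$$J^\circ(t+3\pi i)-J^\circ(t-3\pi i)=i\Phi(t).\tag{2.1}$$

The Maya diagram of a partition $\rho$ is the set $\{\rho_j-j+\frac12\}_{j\ge1}$. Let $\sum^\rho_m$ denote the sum over its positive elements minus the sum over the negative half-integers that it omits. Then $\sum^\rho_m1=0$, $\sum_m^\rho m=|\rho|$, and $\sum_m^\rho m^2/2$ is the sum of the contents of $\rho$.

Exponentiate [GW, Proposition 2.1], insert [GW, Theorem 3.1], and use the sheaves/Gromov–Witten correspondence [B2, MS]. The result is the formal identity
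$$e^{G-G^\circ}=\sum_\rho(-e^{-3t})^{|\rho|}\exp\sum\nolimits^\rho_m\Big(\frac{9i\hbar}2m^2-3iF_t(t-3i\hbar m,\hbar)\Big).\tag{2.2}$$
Guo and Wu deduce that $(\mathcal G_d-\mathcal G_d^\circ)/\sin^2(\hbar/2)$ is a Laurent polynomial in $q$ [GW, Remark 4.3]. Thus $\mathcal G_d$ and $\mathcal G^\circ_d$ are even, $2\pi$-periodic trigonometric polynomials of degree at most $(d-1)(d-2)/2$, and
$$\mathcal G_d(0)=\mathcal G^\circ_d(0)=\Omega_d(0)=n_{0,d}.$$

**Lemma 2.** *For $\operatorname{Re}t>C$, the functions $J,J^\circ,\Phi$ converge for generic $\hbar$. They extend continuously to all $\hbar>0$ and are holomorphic in $t$. Locally uniformly in $\hbar$,*
$$J-J_0,\ \ J^\circ-J_0=O(|t|^2e^{-\delta\operatorname{Re}t}),\qquad \Phi=\frac{t^2}{2\hbar}-\frac{\hbar+\tilde\hbar}8+O(|t|e^{-\delta\operatorname{Re}t}).$$

*Proof.* The genus-zero potential converges by the mirror theorem, so $|n_{0,d}|\le C^d$. Betti numbers are nonnegative, so the coefficients of $\Omega_d$ are at most $C^d$ in absolute value. By polynomial division, the same holds for $\mathcal G^\circ_d$.

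We have $\sum_m^\rho q^{3dm}=(q^{3d/2}-q^{-3d/2})\sum_{\square\in\rho}q^{3d\,\mathrm{content}(\square)}$. The first factor cancels the denominators in the coefficient of $e^{-dt}$ in $F$. So the $F_t$ part of the exponent in (2.2) is $O(|\rho|e^{-\operatorname{Re}t})$, uniformly in real $\hbar$. For large $\operatorname{Re}t$, the sum (2.2) therefore converges and is close to 1. Cauchy's estimate and Möbius inversion give $|\mathcal G_d|\le C^d$ on the real line.

Put $\mathcal N_d(s)=\Omega_d(\hbar s)+\cos^{d-1}(\hbar s/2)\,\big(\mathcal G_d(2\pi s)-n_{0,d}\big)$. The second summand vanishes to second order at the integers. For generic $\hbar$, summing the residues at $s=k$ and $s=\beta k$ gives
$$J-J_0=\sum_d\frac1{8i}\oint\frac{\mathcal N_d(s)\,e^{-dts}\,ds}{s\,\sin^2(\pi s)\sin(\hbar s/2)}.\tag{2.3}$$
The contour is the positively oriented boundary of the region $\operatorname{Re}s\ge\frac12\min(1,\beta)$, $|\operatorname{Im}s|\le\eta$. Each integral is continuous in $\hbar>0$.

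Take $\eta=1/(d^2|t|)$. Then $|\mathcal N_d|\le C^d$ on the contour, and the reciprocal sines contribute $O(\eta^{-2})$ per unit length. This proves the claim for $J$, and likewise for $J^\circ$. For $\Phi$, sum in the same way the residues of
$$-\frac{3\pi d}2\,\frac{\Omega_d((\hbar+2\pi)s)\,e^{-dts}}{s\sin(\pi s)\sin(\hbar s/2)} .$$
Here the sines contribute $O(\eta^{-1})$. ∎

Since $t(\mu+2\pi in)=t(\mu)+6\pi in$, the terms of $\Xi^{\rm top}$ decay like $|\kappa|^{-cn^2}$. So $\Xi^{\rm top}$ is holomorphic for $|\kappa|>r_0$, with $r_0$ locally uniform in $\hbar$, and it is continuous in $\hbar$. Moreover,
$$\log|\Xi^{\rm top}|\le C\log^3|\kappa|,\qquad \Xi^{\rm top}=e^{J_0(3\mu)}\big(1+O(\kappa^{-\delta})\big)\quad(\kappa\to+\infty).\tag{2.4}$$

**Proposition 3.** *With $t=t(\mu)$ and $m=\frac12,\frac32,\dots$,*
$$\Xi^{\rm top}=e^{J^\circ(t)}\prod_{m}\big(1+e^{-i\Phi(t-6\pi im)}\big)\big(1+e^{i\Phi(t+6\pi im)}\big).$$
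*The large zeros of $\Xi^{\rm top}$ are simple. They are the points $-\lambda$ with $e^{i\Phi(3\tau(\lambda))}=-1$.*

*Proof.* As $\Phi$ is real on the real axis, Lemma 2 gives
$$\operatorname{Im}\Phi=\operatorname{Im}t\,\big(\operatorname{Re}t/\hbar+o(1)\big)\qquad(\operatorname{Re}t\to\infty).$$
So the product converges absolutely and has the stated zeros. By continuity, we may prove the identity for generic $\hbar$ only.

Put $W_m=e^{-i\Phi(t-6\pi im)}$ for $m\in\mathbb Z+\frac12$. Consider the sets $\mathcal M\subset\mathbb Z+\frac12$ that differ from the negative half-integers in finitely many places. Give $\mathcal M$ the weight
$$\prod_{0<m\in\mathcal M}W_m\prod_{0>m\notin\mathcal M}W_m^{-1}.$$
The infinite product is the sum of all these weights.

Each $\mathcal M$ is uniquely the translate, by an integer $n$, of the diagram of a partition. Identity (2.2), evaluated at $(\beta t+\pi i,\tilde\hbar)$, says that the weights with $n=0$ sum to $e^{J(t)-J^\circ(t)}$. Translation by $n$ replaces $t$ by $t-6\pi in$ and, by (2.1), multiplies the weight by $e^{J^\circ(t-6\pi in)-J^\circ(t)}$. So the weights with given $n$ sum to $e^{J(t-6\pi in)-J^\circ(t)}$. ∎

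## 3. The NS free energy as a connection coefficient

Let
$$E(a)=\exp\sum_{m\ge1}\frac{(-a)^m}{m(q^{m/2}-q^{-m/2})},\qquad\text{so that}\quad E(a)=(1+q^{1/2}a)E(qa).$$
Let $c(Q)=e^{iF_t}$, evaluated at $e^{-t}=-Q$. On series in $a^{\pm1}$, define the operators
$$Na^m=ma^m,\qquad \mathsf D=Q^Nq^{-3N^2/2},\qquad \hat Q=Qq^{-3N},\qquad a'=q^{3/2}a^{-1}\hat Q=\mathsf D^{-1}a^{-1}\mathsf D .$$
The operator $\mathsf D$ maps power series in $(a,Q/a)$ to power series in $(Qa,1/a)$.

**Proposition 4.** *There is a series $\Theta=1+\sum_{k\ge1}\sum_{|m|\le k}\theta_{mk}a^m\hat Q^k$ such that $\Theta_1=E(a)\Theta^{-1}$ and $\Theta_2=E(1/a)^{-1}\Theta^{-1}$ satisfy*
$$\mathsf D\,\Theta_1=\Theta_2\,\mathsf D\,c(\hat Q).\tag{3.1}$$

*Proof.* We use the main theorem of Bousseau [B1], with his $(uv)^{1/2}$ equal to $q^{-1/2}$. His consistent scattering diagram lies in the region $y+x^2/2>0$. A ray of class $m\in\mathbb Z^2$ moves in direction $-m$. The initial rays leave the points $(n,-n^2/2)$ with classes $m=\pm(1,-n)$ and carry the elements $E(-\mathsf z^m)$. We identify his quantum torus with ours by
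$$a=-\mathsf z^{(-1,0)},\qquad a'=-\mathsf z^{(1,-1)},\qquad \hat Q=-\mathsf z^{(0,-1)}.$$

By his theorem and $\chi$-independence [MS], for each $d\ge1$ and $\chi\in\mathbb Z$ the line $x=\chi/d-3/2$ carries, at large height, the element
$$\exp\sum_{k\ge1}\frac{\Omega_d(k\hbar)\,(-\hat Q)^{dk}}{k(q^{k/2}-q^{-k/2})}.$$
So the product of the asymptotic vertical rays over a half-open unit interval is $c(\hat Q)$. Later crossings multiply on the left. This convention can be checked on the first vertical ray, where it reads $(a'a-aa')/(q^{1/2}-q^{-1/2})^2=-\Omega_1\hat Q/(q^{1/2}-q^{-1/2})$.

Put $\varphi_x(m)=-m_1x-m_2$. This is positive on rays and additive at collisions. It increases by $|m_1|$ per unit of horizontal travel, and it is at least $\frac12$ when an initial ray first collides. So a vertical strip of bounded width contains only finitely many rays with bounded $\varphi$. The function $y+x^2/2$ increases along rays, so only initial rays occur where it is less than $\frac18$.

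Every ray in $n<x<n+1$ satisfies $\varphi_n,\varphi_{n+1}\ge0$. Indeed, this holds for the two initial rays born in the strip and for every ray entering through a side, and it is preserved by addition. The same argument then shows that every ray in $|x-n|<\frac12$, except the two initial rays born there, satisfies $\varphi_{n\pm1}\ge0$.

Fix an irrational $x_0\in(0,\frac14)$ and consider the region
$$x_0\le x\le x_0+1,\qquad y+x^2/2\ge\tfrac1{16}.$$
All its rays carry power series in $a,a'$, and only finitely many matter modulo a given degree. Let $\Theta$ be the ordered product up its left side. It has the stated form because $\varphi_{\pm1}\ge0$ there.

The diagram is invariant under $(x,y)\mapsto(x+1,y-x-\frac12)$. This map sends $a^{-1}$ to $a'$ and fixes $\hat Q$, so the product up the right side is $\mathsf D^{-1}\Theta\mathsf D$. The bottom side crosses two initial rays. Consistency gives
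$$c(\hat Q)\,\Theta=\mathsf D^{-1}\Theta\mathsf D\;E(a')E(a),$$
which is (3.1). ∎

Put $g=\Theta^{-1}1$. After multiplying $\Theta$ on the left by a series in $\hat Q$, we may assume that the $a^0$ coefficient of $g$ is 1. By (3.1),
$$\mathsf D\big(E(a)g\big)=c(Q)\,E(1/a)^{-1}g.\tag{3.2}$$
For generic $\hbar$, the series $E^{\pm1}$ converge in the unit disc.

**Lemma 5.** *Let $\hbar$ be generic and let $Q=\epsilon^2$ be small.*

*(i) On $e^{-2}|\epsilon|\le|a|\le e^2/|\epsilon|$, the series $g$ converges and $g=1+O(\epsilon)$.*

*(ii) Let $g'\neq0$ be holomorphic near $|\epsilon|\le|a|\le1/|\epsilon|$. Suppose it satisfies (3.2) with a constant $c'$ in place of $c(Q)$, where $\frac12\le|c'|\le2$. Then $c'=c(Q)$ and $g'\in\mathbb Cg$.*

In (ii), $Eg'$ is expanded on the inner circle and the right side on the outer circle.

*Proof.* Write $g'=\sum\epsilon^{|m|}\gamma_ma^m$, $E=\sum e_ja^j$ and $E^{-1}=\sum e'_ja^j$. The equation becomes
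$$q^{-3m^2/2}\sum_{j\ge0}e_j\,\epsilon^{m+|m-j|}\gamma_{m-j}=c'\sum_{j\ge0}e_j'\,\epsilon^{-m+|m+j|}\gamma_{m+j}.$$
Both exponents of $\epsilon$ are at least $j$. So on $\ell^1(\mathbb Z)$, with or without the weight $e^{2|m|}$, this is a holomorphic $O(\epsilon)$ perturbation of the system
$$q^{-3m^2/2}\gamma_m=0\ \ (m<0),\qquad(1-c')\gamma_0=0,\qquad c'\gamma_m=0\ \ (m>0).$$
The equations with $m\ne0$ determine $\gamma$ from $\gamma_0$. The remaining equation has the form $c'=1+O(\epsilon)$ and has a unique solution, holomorphic in $\epsilon$. The formal solution is unique for the same reason, so it is the Taylor series of this one. ∎

Let the quantum torus act by $e^{x_2-x_1}=a$ and $U_1=e^\tau q^N$, with $Q=e^{-3\tau}$. Then $O=e^\tau\mathsf L_1$, where we define
$$
\begin{aligned}
\mathsf L_1&=(1+q^{1/2}a)q^N+Qqa^{-1}q^{-2N},\\
\mathsf L_2&=(1+q^{-1/2}a^{-1})q^N+Qq^{-1}a\,q^{-2N},\\
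\mathsf L&=q^N+Q(q^{-1}a+q^{1/2}+q^{-1/2}+qa^{-1})q^{-2N}.
\end{aligned}
$$
Direct computation gives
$$\mathsf L_1=E(a)\,\mathsf L\,E(a)^{-1},\qquad\mathsf L_2=E(1/a)^{-1}\mathsf L\,E(1/a),\qquad\mathsf D\mathsf L_1=\mathsf L_2\mathsf D.$$
So $\mathsf Lg$ also solves (3.2), and Lemma 5 gives
$$\mathsf Lg=\Lambda(Q)\,g,\qquad\text{equivalently}\qquad O=\Theta_1\,U_1\Lambda(U_1^{-3})\,\Theta_1^{-1},\tag{3.3}$$
for a convergent series $\Lambda=1+O(Q)$.

We need two consequences. Put $z=\kappa^{-3}$, $u=U_1/\kappa$ and $P=1+O/\kappa$. Work in the ring $\mathbb C(u)[[a,z/a]]$, where $ua=qau$ and $z$ is central. For $X$ in this ring, with $a^0$ component $X_0$, put
$$\operatorname{res}X=-\sum_{u\ne0,\infty}\operatorname{Res}\,X_0\,\frac{du}u .$$
All nonzero poles below lie at points $u=-q^j$. We also allow powers of $\log(-u)$, which is given the value $ij\hbar$ at $-q^j$. The functional res is a trace, because it is invariant under $u\mapsto qu$. Let $\langle X\rangle$ be the $a^0$ coefficient of $\Theta_1^{-1}X\Theta_11$, evaluated at $e^\tau=-e^{t/3}$.

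**Lemma 6.** *The mirror map $t=t(\mu)$ satisfies $\kappa=e^{t/3}\Lambda(-e^{-t})$. With $t'=dt/d\mu$,*
$$\operatorname{res}(XP^{-1})=\frac{t'}3\langle X\rangle,\qquad c_m:=[a^m]\sum_{n\ge0}(-O/\kappa)^n=\frac{t'}3\langle a^{-m}\rangle.\tag{3.4}$$
*Here $[a^m]$ is the coefficient of the monomial $a^m$ in the quantum torus. Moreover,*
$$\langle N\rangle=-iF_{tt},\qquad F_{t\hbar}=-\tfrac32\langle N^2\rangle+\Sigma,\qquad\Sigma:=\sum_{m\ne0}\frac{(-1)^m\cos(m\hbar/2)}{4\sin^2(m\hbar/2)}\langle a^m\rangle.\tag{3.5}$$

*Proof.* For the moment define $t=3\mu+O(z)$ by the stated equation. By (3.3),
$$\operatorname{res}(XP^{-1})=\operatorname{res}\Big(\Theta_1^{-1}X\Theta_1\,\big(1+u\Lambda(zu^{-3})\big)^{-1}\Big).$$
Only the formal root $u=-e^{t/3}/\kappa$ contributes, and it gives $\frac{t'}3\langle X\rangle$.

The coefficients of $P^{-1}$ vanish at $u=\infty$, and their expansion at $u=0$ is $\sum(-O/\kappa)^n$. So the residue theorem gives $\operatorname{res}(a^{-m}P^{-1})=c_m$. The case $m=0$ shows that $t$ is the mirror map.

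Let $\partial$ be $Q\partial_Q$ or $\partial_\hbar$. Take the logarithmic derivative of (3.1), and then its $(0,0)$ matrix entry. The terms containing $\partial\Theta$ cancel, which leaves
$$\partial\log c=\big\langle\partial\log\mathsf D+\partial\log E(a)+\partial\log E(1/a)\big\rangle .$$
This is (3.5). The sum $\Sigma$ is well defined because $\langle a^m\rangle=O(Q^{|m|})$. ∎

In particular, $\lambda=e^\tau\Lambda(e^{-3\tau})$ for $\tau=\tau(\lambda)$.

## 4. The large eigenvalues

Diagonalize $\alpha=x_2-x_1$, and put $p=-x_3/2=i\hbar\partial_\alpha$. The quadratic form of $O$ is
$$\int 2\cosh(\alpha/2)\,|\psi(\alpha+i\hbar/2)|^2\,d\alpha+\int|\psi(\alpha-i\hbar)|^2\,d\alpha .$$

We first recall the factorization of [KM]. Write $\alpha=x+iy$. Let p.f. denote the average of the contours passing just above and just below $0$, and put
$$\log h(\alpha)=\mathrm{p.f.}\!\int_{\mathbb R}\frac{e^{ik(\alpha+i\hbar)}\,dk}{4k\sinh(\pi k)\sinh(3\hbar k/2)} .$$
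Then $|h|^2=2\cosh(x/2)$ on $y=\hbar/2$, and $|h|=1$ on $y=-\hbar$. The function $h$ continues holomorphically to $y\ge-2\hbar$. Its zeros are $i(\pi+\hbar/2+2\pi n+3\hbar m)$ with $m,n\ge0$. For bounded $y$ and $|x|\ge1$, we have $|h|\asymp e^{|x|(1+y/\hbar)/6}$.

By Phragmén–Lindelöf, multiplication by $h$ maps the form domain onto $D(e^{p/2})\cap D(e^{-p})$. The form equals $\|e^{p/2}h\psi\|^2+\|e^{-p}h\psi\|^2$. Hence
$$O^{-1}=h^{-1}\,(e^p+e^{-2p})^{-1}\,\bar h^{-1}.\tag{4.1}$$

Suppose $O\psi=\lambda\psi$. Applying (4.1) twice shows that $h\psi$ is holomorphic and bounded near the strip $-2\hbar\le y\le\hbar$. Reflecting the two boundary conditions on $h$ turns the eigenvalue equation into
$$2\cosh\big(\tfrac\alpha2+\tfrac{i\hbar}4\big)\,\psi(\alpha+i\hbar)+\psi(\alpha-2i\hbar)=\lambda\psi(\alpha).\tag{4.2}$$
So $\psi$ continues meromorphically upward, with poles only on the positive imaginary axis. Induction with (4.2) gives
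$$|\psi(x+iy)|\le C^{1+|y|}e^{-|x|(1+y/\hbar)/6}\qquad(|x|\ge1,\ y\ge-2\hbar).\tag{4.3}$$

The unitary operator
$$\mathsf R\psi(\alpha')=\frac{e^{-i\pi/12}}{\sqrt{6\pi\hbar}}\int e^{i(\alpha^2+4\alpha\alpha'+\alpha'^2)/12\hbar}\,\psi(\alpha)\,d\alpha\tag{4.4}$$
permutes the $x_j$ cyclically and fixes the unit Gaussian $\phi\propto e^{-\sqrt3\alpha^2/12\hbar}$. So $\mathsf R^3=1$, and $\mathsf R$ commutes with $O$.

Let $f(\alpha)=\Phi_{\mathsf b}(\alpha/2\pi\mathsf b)$ be Faddeev's quantum dilogarithm, with $\hbar=2\pi\mathsf b^2$ [FKV]. It is unimodular on $\mathbb R$. Its poles are $i(\pi+\hbar/2+2\pi n+\hbar m)$ with $m,n\ge0$, and its zeros are their negatives. It satisfies
$$f(\alpha)=(1+q^{1/2}e^\alpha)f(\alpha+i\hbar),\qquad f(\alpha)f(-\alpha)=e^{i\alpha^2/2\hbar+i(\hbar+\tilde\hbar)/24}.$$
Put $a=e^\alpha$ and $\tilde a=e^{\beta\alpha}$, and let a tilde on $E,\mathsf D,c$ indicate the parameter $\tilde\hbar$. For generic $\hbar$ and $x<0$, we have $f=E(a)\tilde E(\tilde a)$.

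**Proposition 7.** *For generic $\hbar$, every sufficiently large eigenvalue $\lambda$ is simple and satisfies $e^{i\Phi(3\tau(\lambda))}=-1$.*

*Proof.* Put $\tau=\tau(\lambda)$, $Q=e^{-3\tau}$ and $\tilde Q=e^{-3\beta\tau}$. Let $\psi\ne0$ be an eigenfunction with $\mathsf R\psi=\omega\psi$, so $\omega^3=1$. Put
$$e_\pm(\alpha)=e^{-i(\tau\alpha\pm\alpha^2/4)/\hbar},\qquad\chi=e_+\,f(\alpha)\,g(a)=e^{i(\hbar+\tilde\hbar)/24}\,e_-\,f(-\alpha)^{-1}g(a).$$
By (3.3) and Lemmas 5 and 6, $\chi$ solves (4.2) on the strip $|x|\le\frac32\tau+2$.

*Step 1: a periodic limit.* We claim that $H=\psi/\chi$ is holomorphic on the upper half of this strip. For $0\le y\le\hbar$, this holds because the zeros of $h$ are poles of $f$. It propagates upward by
$$H(\alpha+i\hbar)=\frac{\lambda\psi(\alpha)-\psi(\alpha-2i\hbar)}{e^\tau e_+(\alpha)f(\alpha)\,g(qa)},$$
since $f(\alpha-2i\hbar)/f(\alpha)$ is entire.

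The difference $\Delta(\alpha)=H(\alpha+i\hbar)-H(\alpha)$ satisfies
$$\Delta(\alpha)=Q(q^{-1}a+q^{1/2}+q^{-1/2}+qa^{-1})\frac{g(q^{-2}a)}{g(qa)}\big(\Delta(\alpha-i\hbar)+\Delta(\alpha-2i\hbar)\big).$$
The coefficient is at most $Ce^{-3\tau/2}$, with $C$ independent of $\lambda$. So there is an $i\hbar$-periodic holomorphic function on the strip, which we write as $\tilde g(\tilde a)$, such that
$$H=\tilde g+O\big((Ce^{-3\tau/4})^{y/\hbar}\big).\tag{4.5}$$

*Step 2: $\tilde g\ne0$.* Let $x_*=-\frac32\tau-1$. For large real $\alpha'$, (4.3) lets us move the contour in (4.4) so that it descends from $x_*+i\infty$ to $x_*$ and then runs to $+\infty$. On the vertical ray, the integrand is
$$O\Big(|H|\exp\big(-y(\operatorname{Re}\alpha'-\tfrac32\tau+1)/3\hbar\big)\Big).$$
So the new integral represents $\omega\psi(\alpha')$ for $\operatorname{Re}\alpha'>\frac32\tau-1$ and $\operatorname{Im}\alpha'\ge0$.

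Suppose $\tilde g=0$. By (4.5), the representation then holds for $\operatorname{Re}\alpha'>-\frac34\tau+C$. For large $\tau$, it shows that $\psi$ has no poles and that (4.3) also holds for $|x|\le1$. We can then push the whole contour in (4.4) to $+i\infty$. This gives $\psi(\alpha')=0$ for large real $\alpha'$, a contradiction.

*Step 3: matching.* Take $\alpha'=\frac32\tau+iy'$ and put $s=\alpha-\alpha'+3\tau$. Completing the square gives
$$\omega\,\frac{\psi(\alpha')}{e_-(\alpha')}=\frac{e^{-i\pi/12+3i\tau^2/2\hbar}}{\sqrt{6\pi\hbar}}\int e^{-is^2/6\hbar}\,(fgH)(\alpha)\,ds .$$
Deform the contour as follows. It descends $\operatorname{Re}s=-1$ to $s=-1$, crosses to $s=1$, descends $\operatorname{Re}s=1$ to the real $\alpha$-axis, and then runs to the right.

We have $|e^{-is^2/6\hbar}|=e^{\operatorname{Re}s\operatorname{Im}s/3\hbar}$. As $y'\to\infty$, the last piece therefore tends to zero. By dominated convergence, we may replace $H$ by $\tilde g$ and prolong the second vertical piece to $-i\infty$, with error $o(1)$.

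On $|\operatorname{Re}s|\le1$, the function $fg\tilde g$ is an absolutely convergent series in the exponentials $e^{(m+\beta n)\alpha}$. The Gaussian integral of such an exponential is
$$\sqrt{6\pi\hbar}\,e^{-i\pi/4}\;Q^mq^{-3m^2/2}\;\tilde Q^ne^{-3i\tilde\hbar n^2/2}\;e^{(m+\beta n)\alpha'},$$
because the cross term is $e^{-6\pi imn}=1$. Hence, at $\alpha'$ and up to $o(1)$,
$$\omega\,e^{i(\hbar+\tilde\hbar)/24}\,\frac{g}{E(1/a)}\,\frac{\tilde g}{\tilde E(1/\tilde a)}=e^{-i\pi/3+3i\tau^2/2\hbar}\;\mathsf D(Eg)\;\tilde{\mathsf D}(\tilde E\tilde g).$$
Both sides are almost periodic in $y'$, so they are equal.

Divide by (3.2). We find that $\tilde g$ solves the $\tilde\hbar$ version of (3.2) with a constant of modulus one. By Lemma 5(ii), $\tilde g$ lies in a fixed line, and
$$c(Q)\,\tilde c(\tilde Q)=\omega\exp i\Big(\frac\pi3-\frac{3\tau^2}{2\hbar}+\frac{\hbar+\tilde\hbar}{24}\Big).$$
Cubing gives $e^{i\Phi(3\tau)}=-1$. The same equation determines $\omega$ from $\lambda$. The linear map $\psi\mapsto\tilde g$ is injective by Step 2, so $\lambda$ is simple. ∎

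## 5. Asymptotics for small $\hbar$

**Proposition 8.** *For every $K$ there is $\hbar_K>0$ such that, for generic $\hbar<\hbar_K$,*
$$\Xi/\Xi^{\rm top}=1+O(\kappa^{-K})\qquad(\kappa\to+\infty).$$

The terms $n\neq0$ of $\Xi^{\rm top}$ and the term $G$ of $J$ make a relative contribution $O(\kappa^{-3\beta})$. So it suffices to compare $\log\Xi$ with $J_0+\frac1{2\pi}(tF_t+\hbar F_\hbar-F)$. In this section, all series in $z$ are truncated at a fixed order, and $\hbar$ is small depending on that order.

### 5.1. A Mellin transform

Write $x_j=bX_j$ with $b=\sqrt\hbar$. For $\mathbf u\in[0,\infty)^4\setminus\{0\}$, put
$$P(\mathbf u)=u_0+u_1U_1+u_2U_2+u_3U_3,\qquad\sigma(\mathbf u)=(\phi,P(\mathbf u)^{-1}\phi).$$
We claim that for each $M$, the function $\sigma$ is $C^M$ in $(\mathbf u,b)$ for small $b\ge0$, up to the boundary.

We use the Combes–Thomas argument. Let $\mathcal D_r$ be the intersection of the domains of $e^{\ell(X)}$ over real linear forms with $|\ell|\le r$, where $r\le1$.

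Suppose first that $u_0>0$. For $|\arg u_j|\le\pi/4$, $j\ge1$, the forms $P(\mathbf u)$ are a holomorphic sectorial family with real part at least $u_0$. For imaginary $\ell$, conjugation by $e^\ell$ rescales the $u_j$. By analytic continuation, for real $\ell$ it rotates them through angles $O(b)$. Hence $P(\mathbf u)^{-1}$ is bounded on $\mathcal D_r$.

If instead $u_j>0$, factor $U_j^{1/2}$ out of $P(\mathbf u)$ on each side and argue in the same way. In every case we obtain a two-sided inverse $\mathcal D_r\to\mathcal D_{r-Cb}$, locally bounded in $\mathbf u$. Iterating the resolvent identity proves the claim.

With $\ell=\sum s_jx_j$ and $s_0=1-s_1-s_2-s_3$, define
$$T(s_1,s_2,s_3)=e^{-(\phi,\ell^2\phi)/2}\int\sigma(1,u_1,u_2,u_3)\prod_{j=1}^3u_j^{s_j}\frac{du_j}{u_j}.$$
As $\sigma$ is homogeneous of degree $-1$, this converges when all four $s_j$ have positive real part. Taylor's formula in the four charts $u_j=1$ continues $T$ meromorphically as far as we need. It has simple poles along $s_j=0,-1,\dots$, and the residues are Mellin transforms of Taylor coefficients of $\sigma$. Integration by parts gives decay on vertical lines. The function $T$ is cyclically symmetric.

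Taking the expectation in $\phi$ convolves the Weyl symbol with a Gaussian, and the prefactor in $T$ undoes this. So we may compute the residues from Weyl symbols.

The coherent-state formula for the trace gives
$$2\pi\hbar\,\partial_\mu\log\Xi=\int_{\mathbb R^2}\sigma(1,e^{\xi_1-\mu},e^{\xi_2-\mu},e^{\xi_3-\mu})\,d\xi_1d\xi_2=\int T(s,s,s)\,z^{-s}\frac{ds}{2\pi i},\tag{5.1}$$
where $\xi_3=-\xi_1-\xi_2$ and $0<\operatorname{Re}s<\frac13$. Put
$$\mathcal H(\varepsilon_1,\varepsilon_2,\varepsilon_3)=\varepsilon_1\varepsilon_2\varepsilon_3\,\kappa^{\varepsilon_1+\varepsilon_2+\varepsilon_3}\sum_{k\ge0}z^k\,T(\varepsilon_1-k,\varepsilon_2-k,\varepsilon_3-k).$$
This is holomorphic at the origin. Let $\mathcal H_2$ be its quadratic part. Moving the contour to the left shows that the asymptotic expansion of (5.1) is $\mathcal H_2(1,1,1)$. Every cyclically symmetric quadratic form satisfies
$$\mathcal H_2(1,1,1)=9\,\mathcal H_2(1,0,0)-3\,\mathcal H_2(1,-1,0).\tag{5.2}$$

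### 5.2. The two terms of (5.2)

The residues at $s_2=s_3=-k$ come from the component $(P^{-1})_0$ of §3. Evaluate its Mellin transform by residues and use (3.4):
$$\mathcal H(\varepsilon,0,0)=\frac{\pi\varepsilon}{\sin\pi\varepsilon}\cdot\frac{t'}3\,\big\langle e^{\varepsilon(t/3+i\hbar N)}\big\rangle .$$
The branches of $\log(-u)$ agree with those of §3 because $\hbar$ is small. Therefore
$$\mathcal H_2(1,0,0)=\frac{t'}3\Big(\frac{\pi^2}6+\frac12\big\langle(t/3+i\hbar N)^2\big\rangle\Big).\tag{5.3}$$

For the second term, put $Y=U_1+U_2=f(\alpha)U_1f(\alpha)^{-1}$. We have $YU_3Y=a+a^{-1}+q^{1/2}+q^{-1/2}$ and $Ya=qaY$. So the coefficient of $u_3^k$ in $(1+Y+u_3U_3)^{-1}$ has the form
$$\sum_{|m|\le k}a^{m/2}r_{km}(Y)\,a^{m/2},$$
with $r_{km}$ rational. The constant Laurent coefficient of $r_{km}$ at $Y=0$ is the coefficient of $z^k$ in $c_m$. Indeed, both are obtained from the words with $2k$ letters $Y$ and $k$ letters $U_3$.

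Let $S$ be the double sine function with periods $1$ and $\beta$, normalized to have a pole of residue 1 at $0$. It satisfies
$$S(s+1)=2\sin(\hbar s/2)\,S(s),\qquad S(s)S(1-s)=\frac{\pi\hbar}{\sin\pi s},$$
$$\gamma(\hbar):=(\log S)'''(1)=-\frac12\int_0^\infty k^2\Big(\coth\frac k2\coth\frac{\beta k}2-1\Big)dk .$$
The Weyl symbol of $Y^{-s}$ is $e^{-sx_1}f(\alpha+i\hbar s/2)/f(\alpha-i\hbar s/2)$. The Ramanujan integral of [FKV] reads
$$\int_{\mathbb R}\frac{f(\alpha+i\hbar s/2)}{f(\alpha-i\hbar s/2)}\,e^{s'\alpha}d\alpha=\frac{S(s')S(s-s')}{S(s)}\qquad(0<\operatorname{Re}s'<\operatorname{Re}s<1+\beta).$$
Hence the residue of $T$ at $s_3=-k$, evaluated at $s_1=\varepsilon_1-k$ and $s_2=\varepsilon_2-k$, is the continuation of
$$\sum_m\frac{S(\varepsilon_1-m)S(\varepsilon_2+m)}{S(\varepsilon_1+\varepsilon_2)}\int_0^\infty r_{km}(Y)\,Y^{\varepsilon_1+\varepsilon_2}\frac{dY}Y.\tag{5.4}$$
As $\varepsilon_1+\varepsilon_2\to0$, the zero of $1/S$ selects the constant coefficient of $r_{km}$. So
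$$\mathcal H(\varepsilon,-\varepsilon,0)=\sum_m\frac{\pi\hbar\,\varepsilon^2\,c_m}{2\sin(\hbar(\varepsilon-m)/2)\,\sin\pi(\varepsilon-m)} .$$
By (3.4), this gives
$$\mathcal H_2(1,-1,0)=\frac{t'}3\Big(\frac{\pi^2}6+\frac{\hbar^2}{24}-\hbar^2\Sigma\Big).\tag{5.5}$$

Insert (5.3) and (5.5) in (5.2), and use (3.5). The result is
$$\partial_\mu\log\Xi\sim t'\Big(\frac{t^2}{12\pi\hbar}+\frac\pi{6\hbar}-\frac\hbar{48\pi}+\frac{tF_{tt}+\hbar F_{t\hbar}}{2\pi}\Big).$$
This is the $\mu$-derivative of $J_0+\frac1{2\pi}(tF_t+\hbar F_\hbar-F)$.

### 5.3. The constant term

By (5.1), the constant term in the expansion of $\log\Xi$ is $A^*=\frac1{6\pi\hbar}[s^0]\,T(s,s,s)$. We must show that $A^*=A$.

We have $\hbar\partial_\hbar U_j=\frac12x_jU_j$. By cyclic symmetry,
$$\hbar\partial_\hbar\operatorname{Tr}P^{-1}=-\tfrac32\operatorname{Tr}\big(\kappa^{-1}x_1U_1P^{-2}\big).$$
Replacing $P^{-1}$ by $P^{-2}$ multiplies $T$ by $s_0$. Regard $T$ as a function of $(s_0,s_2,s_3)$. Taking Mellin transforms gives
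$$\hbar^2\partial_\hbar\big(T(s,s,s)/\hbar\big)=-\tfrac{3s}2\,(\partial_{s_2}+\partial_{s_3})T\,\big|_{(s_0,s_2,s_3)=(-3s,s,s)}.\tag{5.6}$$

By (5.4) with $k=0$, the residue of $T$ at $s_3=0$ is $S(s_0)S(s_1)S(s_2)/S(1)$. The same formula in the remaining variables holds at $s_2=0$. It holds at $s_0=0$ with $\hbar$ replaced by $3\hbar$, because
$$O=U_1^{1/2}\big(1+e^{x_2-x_1}+e^{x_3-x_1}\big)U_1^{1/2},\qquad[x_2-x_1,x_3-x_1]=3i\hbar .$$
These three residues determine the degree-zero homogeneous part of $T$ at $s_0=s_2=s_3=0$, up to an additive constant. That part is
$$-\frac{\gamma(\hbar)}2\Big(\frac{s_0+s_2}{s_3}+\frac{s_0+s_3}{s_2}\Big)-\frac{\gamma(3\hbar)}2\,\frac{s_2+s_3}{s_0}.$$
So (5.6) gives
$$\partial_\hbar A^*=\frac{9\gamma(\hbar)-\gamma(3\hbar)}{12\pi\hbar^2}.$$
Rescaling the integration variable in $A_c$ and differentiating gives $\partial_\hbar A_c(\hbar/\pi)=\gamma(\hbar)/\pi\hbar^2$. Hence $A^*-A$ is constant.

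Finally, let $\sigma_0=1/\sum u_j$. Taylor expansion in $b$ gives
$$\sigma=\sigma_0+\frac\hbar2\sum_{j,k}(\phi,X_jX_k\phi)\,(u_j\partial_{u_j})(u_k\partial_{u_k})\sigma_0+O(b^3).$$
The second term contributes nothing to $T(s,s,s)$, since $\sum X_j=0$. The first contributes $\Gamma(s)^3\Gamma(1-3s)$, whose constant term is $8\zeta(3)$. So $A^*=4\zeta(3)/3\pi\hbar+o(1)$ as $\hbar\to0$. The same holds for $A$. This proves Proposition 8. ∎

## 6. Passage to all $\hbar$

Put $\alpha=b\mathsf x$ and $p=b\mathsf p$. By (4.1), $\Xi=\det(1+\kappa\,v_b^{1/2}w_bv_b^{1/2})$, where
$$w_b(\mathsf p)=\frac1{e^{b\mathsf p}+e^{-2b\mathsf p}},\qquad\log v_b(\mathsf x)=\mathrm{p.f.}\!\int_{\mathbb R}\frac{e^{ik\mathsf x}\sinh(bk)\,dk}{2k\sinh(\pi k/b)\sinh(3bk/2)} .$$
These formulas continue $\Xi$ holomorphically to complex $b$ near the positive axis. Shifting the contour gives, locally uniformly in such $b$,
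$$\log v_b=-b|\mathsf x|/3+O(e^{-c|\mathsf x|}),\qquad\log w_b=-b\max(\mathsf p,-2\mathsf p)+O(e^{-c|\mathsf p|}).\tag{6.1}$$

**Lemma 9.** *(i) For $\mu\ge1$, we have $\log\Xi(e^\mu)=3\mu^3/4\pi\hbar+O(\mu)$, locally uniformly in $\hbar>0$.*

*(ii) For $\nu\ge1$ and $b$ in a complex neighbourhood of any $b_0>0$, we have $|\Xi(e^{b\nu})\,e^{-3b\nu^3/4\pi}|\le e^{C\nu}$.*

*Proof.* (i) Since $O\ge U_j$, the integrand $\sigma$ in (5.1) is at most $n(\max_j\xi_j-\mu)$, where $n(s)=(\phi,(1+e^sU_1)^{-1}\phi)$. The function $n$ decays exponentially as $s\to+\infty$ and satisfies $n(s)+n(-s)=1$. The triangle $\max\xi_j\le r$ has area $9r^2/2$. So (5.1) is at most $9\mu^2/2+C$, and integration gives the upper bound.

For the lower bound, the Golden–Thompson inequality on each exterior power gives $\Xi\ge\det(1+\kappa e^{\log v+\log w})$. Jensen's inequality in the coherent states $\phi_\zeta$ then gives
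$$\log\Xi\ge\frac1{2\pi}\int_{\mathbb R^2}\big(\mu+(\phi_\zeta,(\log v+\log w)\phi_\zeta)\big)_+\,d\zeta .$$
Gaussian smoothing preserves (6.1), so the right side is $3\mu^3/4\pi\hbar+O(\mu)$.

(ii) The coefficient of $\kappa^n$ in $\Xi$ is
$$\frac1{n!^2(2\pi)^n}\int\prod_jv_b(\mathsf x_j)w_b(\mathsf p_j)\;\big|\det(e^{i\mathsf x_j\mathsf p_k})\big|^2\,d\mathsf x\,d\mathsf p .$$
Let $v,w$ correspond to the parameter $\operatorname{Re}b$. By (6.1), we have $|v_b|\le v(1+\eta)^{1/2}$ and $|w_b|\le w(1+\eta)^{1/2}$, where $\eta(s)=Ce^{-c|s|}$. By Cauchy–Schwarz, $|\Xi|^2$ is at most the product of the determinants at $|\kappa|$ for the pairs $(v(1+\eta),w)$ and $(v,w(1+\eta))$.

Put $B=|\kappa|v^{1/2}wv^{1/2}$ and $\mathsf K=B(1+B)^{-1}$. The first determinant equals $\det(1+B)\det(1+\eta\mathsf K)$. Let $\Pi$ be the projection onto $|\mathsf p|\le M\nu$. Since $\mathsf K\le1$ and $\mathsf K\le B$,
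$$(\operatorname{Tr}\eta\mathsf K)^{1/2}\le\|\eta^{1/2}\Pi\|_2+C|\kappa|^{1/2}\big\|(1-\Pi)v^{1/2}w^{1/2}\big\|_2 .$$
The functions $v^{1/2},w^{1/2}$ and their Fourier transforms decay exponentially. So the right side is $O(\nu^{1/2})$ for large $M$, and $\det(1+\eta\mathsf K)\le e^{C\nu}$. The second determinant is treated symmetrically. Now apply (i) to $\det(1+B)$. ∎

**Proof of Theorem 1(a).** Let $\hbar$ be generic. By Propositions 3 and 7, $\Xi^{\rm top}/\Xi$ is holomorphic for large $|\kappa|$. By (2.4) and Lemma 9, it is polynomially bounded on the positive axis.

The entire function $\Xi$ has order zero. By Wiman's theorem, $|\Xi|\ge1$ on a sequence of circles with radii tending to infinity. On these circles the quotient is at most $\exp(C\log^3|\kappa|)$. By Phragmén–Lindelöf it is polynomially bounded, hence meromorphic at infinity. So we can write
$$\Xi/\Xi^{\rm top}-1=\sum_kr_k(\hbar)\,\kappa^{-k}.$$

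Fix an interval $I=(0,\hbar_*)$. By Proposition 8 and Lemma 9(i), all $r_k$ with $k$ sufficiently negative vanish on $I$. Suppose that $r_j=0$ almost everywhere on $I$ for all $j<k$. We prove the same for $r_k$.

Fix $b_0$ with $b_0^2\in I$. Define a truncation $\Xi^{\rm tr}$ of $\Xi^{\rm top}$ as follows. Keep finitely many $n$, finitely many terms of $t(\mu)$, and finitely many $d$ in (2.3). Also close the contour in (2.3) at a fixed large value of $\operatorname{Re}s$, away from the poles. If enough terms are kept, then for real $b$ near $b_0$,
$$\Xi^{\rm top}-\Xi^{\rm tr}=O\big(e^{J_0(3\mu)}\kappa^{-k-1}\big).$$
For positive integers $\nu$, put $\mu=b\nu$ and
$$\mathsf f_\nu(b)=\kappa^k\,(\Xi-\Xi^{\rm tr})\,e^{-J_0(3\mu)} .$$

On a small disc about $b_0$, the $\mathsf f_\nu$ are holomorphic and $|\mathsf f_\nu|\le e^{C\nu}$. For the term $\Xi$, this is Lemma 9(ii). For $\Xi^{\rm tr}$, the truncated integrals are bounded and
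$$J_0(t+6\pi in)-J_0(3\mu)=\tfrac92\,in\nu^2+O(\nu).$$

For almost every real $b$ in the disc, $\mathsf f_\nu=r_k+O(e^{-\delta\nu})$, with $\delta$ independent of $b$. So the subharmonic functions $\nu^{-1}\log|\mathsf f_{\nu+1}-\mathsf f_\nu|$ are uniformly bounded above, and their upper limit is at most $-\delta$ almost everywhere on the real diameter.

Apply the Poisson inequality on the two half-discs, together with Fatou's lemma. The upper limit is then at most $-\delta/2$ almost everywhere in a complex neighbourhood of $b_0$. By Hartogs' lemma, $|\mathsf f_{\nu+1}-\mathsf f_\nu|\le e^{-\delta\nu/4}$ on a smaller disc for all large $\nu$. So $\mathsf f_\nu$ converges uniformly there.

Thus $r_k$ agrees almost everywhere with a real-analytic function on $I$. By Proposition 8 this function vanishes near $0$, so it vanishes identically. This completes the induction.

We have shown that $\Xi=\Xi^{\rm top}$ near infinity for almost every $\hbar$. By analytic continuation the equality holds on $|\kappa|>r_0$, where $r_0$ is the locally uniform radius of §2. Both sides are continuous in $\hbar$, so it holds for every $\hbar>0$. ∎

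**Proof of Theorem 1(b).** By (a) and Proposition 3, the large eigenvalues are simple and are exactly the solutions of $\Phi(3\tau)\in2\pi(\mathbb Z+\frac12)$. It remains to fix the labelling.

Choose a large $\lambda$ with $\Phi(3\tau(\lambda))=2\pi n$. As $t$ runs vertically from $3\tau-3\pi i$ to $3\tau+3\pi i$, the point $\kappa$ describes a loop about $0$ that meets the negative axis only at $-\lambda$. By (2.1), the argument of $e^{J^\circ}$ increases by $2\pi n$ along this loop.

The other factors in Proposition 3 stay in the right half-plane, and their changes of argument telescope to zero. So exactly $n$ eigenvalues lie below $\lambda$. Since $\Phi$ is increasing, the next eigenvalue $\lambda_n$ satisfies $\Phi=2\pi(n+\frac12)$. ∎

## References

- [B1] P. Bousseau, *Scattering diagrams, stability conditions, and coherent sheaves on $\mathbb P^2$*, arXiv:1909.02985.
- [B2] P. Bousseau, *A proof of N. Takahashi's conjecture for $(\mathbb P^2,E)$ and a refined sheaves/Gromov–Witten correspondence*, Duke Math. J. 172 (2023).
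- [BFGW] P. Bousseau, H. Fan, S. Guo, L. Wu, *Holomorphic anomaly equation for $(\mathbb P^2,E)$ and the Nekrasov–Shatashvili limit of local $\mathbb P^2$*, arXiv:2001.05347.
- [BGR] J. Baerman, A. Grassi, G. Ravazzini, *Higher-rank connections and deformed Schrödinger operators*, arXiv:2605.20338.
- [BGT] G. Bonelli, A. Grassi, A. Tanzini, *Seiberg–Witten theory as a Fermi gas*, arXiv:1603.01174.
- [DKS] C. Doran, M. Kerr, S. Sinha Babu, *$K_2$ and quantum curves*, arXiv:2110.08482.
- [FGZ] J. Fu, S. Guo, Q. Zhang, *The inverse local-relative correspondence and the Nekrasov–Shatashvili vanishing blowup equation*, arXiv:2610.39127.
- [FKV] L. Faddeev, R. Kashaev, A. Volkov, *Strongly coupled quantum discrete Liouville theory I*, Comm. Math. Phys. 219 (2001).
- [GG] A. Grassi, J. Gu, *BPS relations from spectral problems and blowup equations*, arXiv:1609.05914.
- [GHM] A. Grassi, Y. Hatsuda, M. Mariño, *Topological strings from quantum mechanics*, arXiv:1410.3382.
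- [GRZZ] T. Gräfnitz, H. Ruddat, E. Zaslow, B. Zhou, *Enumerative geometry of quantum periods*, arXiv:2502.19408.
- [GW] S. Guo, L. Wu, with an appendix by M. Moreira, *Poincaré polynomials of moduli spaces of one-dimensional sheaves on the projective plane*, arXiv preprint, January 2025.
- [HMMO] Y. Hatsuda, M. Mariño, S. Moriyama, K. Okuyama, *Non-perturbative effects and the refined topological string*, JHEP (2014).
- [KM] R. Kashaev, M. Mariño, *Operators from mirror curves and the quantum dilogarithm*, Comm. Math. Phys. 346 (2016).
- [KS] R. Kashaev, S. Sergeev, *On the spectrum of the local $\mathbb P^2$ mirror curve*, Ann. Henri Poincaré 21 (2020).
- [LST] A. Laptev, L. Schimmer, L. Takhtajan, *Weyl type asymptotics and bounds for the eigenvalues of functional-difference operators for mirror curves*, arXiv:1510.00045.
- [M] M. Mariño, *Spectral theory and mirror symmetry*, arXiv:1506.07757.
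- [MS] D. Maulik, J. Shen, *Cohomological $\chi$-independence for moduli of one-dimensional sheaves and moduli of Higgs bundles*, Geom. Topol. 27 (2023).
- [SWH] K. Sun, X. Wang, M.-x. Huang, *Exact quantization conditions, toric Calabi–Yau and non-perturbative topological string*, JHEP (2017).
- [WZH] X. Wang, G. Zhang, M.-x. Huang, *New exact quantization condition for toric Calabi–Yau geometries*, Phys. Rev. Lett. 115 (2015).
- [Z] S. Zakany, *Quantized mirror curves and resummed WKB*, arXiv:1711.01099.
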